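\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\iu{\mathrm{i}}
\def\E{\mathrm{e}}
\def\di{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\title[Radial potentials and the Dirichlet spectrum]
{Eigenvalue asymptotics, a trace formula and the inverse problem for radial potentials in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded radial potential in a ball of $\R^n$, $n\ge2$, is determined by its Dirichlet spectrum among all bounded real potentials on all Lipschitz domains. No smoothness is assumed, and the eigenvalues carry no angular momentum labels. The proof combines an asymptotic formula, which recovers the spherical means of an arbitrary potential, with a trace formula for its distance from the radial ones.
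\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain, let $V$ be a bounded real function on $\Omega$, and consider the eigenvalue problem
\begin{equation}\label{eq}
-\Delta u+Vu=\lambda u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
We ask whether the spectrum determines $V$ when $\Omega$ is a ball and $V$ is radial.

On an interval the answer is no. An even potential is determined among even potentials \cite{Bo}, but every potential, including zero, belongs to an infinite-dimensional isospectral family \cite{PT}. By separation of variables, the zero potential on a rectangular box is not determined either. Ambarzumian's theorem \cite{Am}, that the zero potential is determined by its spectrum, concerns Neumann conditions. Its multi-dimensional versions \cite{Ha,Da} use the fact that the free ground state is constant, and do not apply to \eqref{eq}.

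Work on radial potentials in a ball has assumed that the competing potential is radial too, and that the eigenvalues are sorted by angular momentum. Carlson and Shubin \cite{CS} showed that two suitable angular momenta leave locally a finite-dimensional set of potentials, and Rundell and Sacks \cite{RS} studied reconstruction from such data. Gobin, Gr\'ebert, Helffer and Nicoleau \cite{GGHN} obtained uniqueness from infinitely many angular momenta, and local uniqueness near zero from certain pairs. Datchev, Hezari and Ventura \cite{DHV} allow non-radial competitors in $\R^n$, but they use the spectra of a whole semiclassical family of operators. For a single unlabelled spectrum, Guillemin and Melrose \cite{GM} determined a symmetric Robin coefficient on an ellipse, and de Hoop, Ilmavirta and Katsnelson \cite{dHIK} proved rigidity of radial wave speeds under radial deformations. We know of no earlier answer to the question above, even for $V=0$.

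We show that the answer is yes in every dimension $n\geq2$, even if the domain is not known in advance (Theorem~\ref{thmain}). The plan of attack comes from Borisov and Freitas \cite{BF}. From the high-frequency asymptotics of the eigenvalues of a damped string they obtain the mean of the damping and the mean of its square. Equality in the Cauchy--Schwarz inequality then singles out the constant dampings. We replace the mean by the orthogonal projection onto radial functions. The eigenvalue asymptotics determine this projection (Theorem~\ref{thas}), a trace formula determines the $L^2$ norm (Theorem~\ref{thtr}), and equality of the two norms singles out the radial potentials. Equality cases between spectral invariants play a similar role in \cite{DHV} and in the recent characterization of balls by their Steklov spectrum \cite{Sp}.

The main work is to find the projection. The idea of reading an Abel transform from the contributions of periodic billiard orbits is present in \cite{GM,dHIK}. The wave trace expansions used there require smooth coefficients, whereas our potentials are only measurable. We therefore work directly with Bessel functions and Poisson summation, in the manner of \cite{BT,CdV}. We make no uniqueness claim for non-radial potentials.

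Section~\ref{sec2} contains the statements. In Section~\ref{sec3} we study the free eigenfunctions and reduce the problem to a lattice sum. This sum is evaluated in Section~\ref{sec4}, which yields the eigenvalue asymptotics. The trace formula and the uniqueness theorem are proved in Section~\ref{sec5}.

\section{Notation and results}\label{sec2}

Throughout, $n\ge2$, $B$ is the unit ball of $\R^n$, and potentials are real. For $V\in L^\infty(B)$ let $H_V=-\Delta+V$ with Dirichlet conditions, and let $\lambda_1(V)\le\lambda_2(V)\le\dots$ be its eigenvalues, repeated according to multiplicity. We write $\overline V(r)$ for the mean of $V$ over the sphere $|x|=r$, and we also regard $\overline V$ as a function on $B$. Its Abel transform is
\[
\mathcal R_V(p)=\int_p^1\frac{\overline V(r)\,r\di r}{\sqrt{r^2-p^2}},\qquad 0<p<1.
\]

Let $N$ be an odd prime and $w$ an integer with $0<w<N/2$. Put
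\[
\alpha_0=\frac{\pi w}{N},\qquad L=2N\sin\alpha_0,\qquad p_0=\cos\alpha_0 .
\]
Thus $L$ is the length of a billiard orbit with $N$ sides and winding number $w$, and $p_0$ is the distance of its sides from the origin. Fix $\psi\in C_0^\infty(1,2)$ with $\psi\ge0$, $\psi\not\equiv0$. For large $K$ set
\[
G(k)=\psi(k/K)\E^{\iu Lk},\qquad g_K(\lambda)=G(\sqrt\lambda\,),
\]
with $g_K(\lambda)=0$ for $\lambda\le0$.

\begin{theorem}\label{thas}
There is a constant $c_*\ne0$, depending only on $n,N,w,\psi$, such that for every $V\in L^\infty(B)$
\[
\sum_{m=1}^\infty\big(\lambda_m(V)-\lambda_m(0)\big)\,g_K(\lambda_m(0))
=c_*K^{n-1/2}\big(\mathcal R_V(p_0)+o(1)\big)
\]
as $K\to\infty$.
\end{theorem}

The numbers $p_0$ are dense in $(0,1)$, and this gives the following.

\begin{corollary}\label{cormean}
If $V_1,V_2\in L^\infty(B)$ and $\lambda_m(V_1)-\lambda_m(V_2)=o(m^{-1/(2n)})$, then $\overline{V_1}=\overline{V_2}$ almost everywhere.
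\end{corollary}

The non-radial part of the potential is measured by a trace formula.

\begin{theorem}\label{thtr}
For every $V\in L^\infty(B)$,
\[
\int_B(V-\overline V)^2\di x
=2(4\pi)^{n/2}\lim_{t\to0+}t^{n/2-2}\sum_{m=1}^\infty\Big(\E^{-t\lambda_m(V)}-\E^{-t\lambda_m(\overline V)}\Big).
\]
\end{theorem}

Together these statements solve the inverse problem.

\begin{theorem}\label{thmain}
Let $V_0\in L^\infty(B)$ be radial, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $V\in L^\infty(\Omega)$. Suppose that the eigenvalues $\lambda_m$ of \eqref{eq} satisfy $\lambda_m=\lambda_m(V_0)$ for all $m$. Then, after a translation, $\Omega=B$ and $V=V_0$ almost everywhere.

If $n\ge3$, the same conclusion holds under the weaker assumption $\lambda_m-\lambda_m(V_0)=o(m^{-2/n})$.
\end{theorem}

The case $V_0=0$ is Ambarzumian's theorem for the Dirichlet problem in a ball. For general potentials we obtain a bound on the size of the isospectral set.

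\begin{corollary}\label{corsize}
If $V_1,V_2\in L^\infty(B)$ have the same spectrum, then $\overline{V_1}=\overline{V_2}$ and $\|V_1\|_{L^2}=\|V_2\|_{L^2}$. In particular, $\|V_1-V_2\|_{L^2}\le2\|V_1-\overline{V_1}\|_{L^2}$.
\end{corollary}

The letters $C$ and $c$ denote positive constants independent of $K$ and of the summation indices.

\section{Asymptotics for the radial eigenfunctions}\label{sec3}

In this section $q\in L^\infty(B)$ is radial, and we study
\[
T_K(q):=\tr\big(q\,g_K(H_0)\big).
\]
The eigenvalues of $H_0$ are $\mu_{\nu j}^2$, where $\nu\in\{n/2-1,\,n/2,\dots\}$ and $\mu_{\nu j}$ is the $j$th positive zero of $J_\nu$. Recall that $\mu_{\nu j}>\max(\nu,j)$. The number $d_\nu$ of spherical harmonics attached to $\nu$ satisfies, with $c_n=2/(n-2)!$,
\begin{equation}\label{mult}
\sum_{\nu\le2K}|d_\nu-c_n\nu^{n-2}|\le CK^{n-2}.
\end{equation}

Write $J_\nu+\iu Y_\nu=M_\nu\E^{\iu\theta_\nu}$, where $M_\nu>0$ and $\theta_\nu(0+)=-\pi/2$. Then $M_\nu^2\theta_\nu'=2/(\pi x)$ and $\theta_\nu(\mu_{\nu j})=\pi(j-1/2)$. At a zero $\mu=\mu_{\nu j}$ we have
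\begin{equation}\label{norm}
\int_0^1rJ_\nu(\mu r)^2\di r=\tfrac12J_\nu'(\mu)^2=\frac{\theta_\nu'(\mu)}{\pi\mu}.
\end{equation}
Consequently,
\begin{equation}\label{T1}
T_K(q)=\sum_{\nu,j}d_\nu\,G(\mu_{\nu j})\frac{Q_\nu(\mu_{\nu j})}{\theta_\nu'(\mu_{\nu j})},
\qquad
Q_\nu(k):=\pi k\int_0^1q(r)\,rJ_\nu(kr)^2\di r.
\end{equation}
Each quotient in this sum is bounded by $\|q\|_\infty$.

For $\nu\ge0$ and $y>0$ define $k=k(\nu,y)>0$ and $\alpha=\alpha(\nu,y)\in(0,\pi/2]$ by
\begin{equation}\label{action}
\nu=k\cos\alpha,\qquad \pi y=k(\sin\alpha-\alpha\cos\alpha).
\end{equation}
These functions are homogeneous of degrees one and zero, and $\alpha$ decreases in $\nu$. Moreover,
\begin{equation}\label{dk}
\partial_\nu k=\frac{\alpha}{\sin\alpha},\qquad
\partial_yk=\frac{\pi}{\sin\alpha},\qquad
k\sin^3\alpha\asymp y,
\end{equation}
and $\max(\nu,\pi y)\le k\le C(\nu+y)$. In sums over $\nu$ and $j$, the symbols $k$ and $\alpha$ always stand for the values at $y=j-1/4$.

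\begin{lemma}\label{lmzero}
There is $j_0$ such that, uniformly in $\nu\ge0$ and $j\ge j_0$,
\[
\mu_{\nu j}=k+O\Big(\frac1{j\sin\alpha}\Big),\qquad
\theta_\nu'(\mu_{\nu j})=\sin\alpha\,\big(1+O(j^{-1})\big).
\]
\end{lemma}

\begin{proof}
In the variable $\ln x$, Bessel's equation reads $v''+(x^2-\nu^2)v=0$. For $x>\nu$ write $\nu=x\cos\alpha_x$. The variation on $(x,\infty)$ of the error-control function in the Liouville--Green theorem \cite[Ch.~6, Th.~2.2]{Ol} is at most
\[
C\int_x^\infty\frac{s^3\di s}{(s^2-\nu^2)^{5/2}}\le C\eta,\qquad \eta:=\frac1{x\sin^3\alpha_x}.
\]
That theorem and the behaviour of $J_\nu+\iu Y_\nu$ at infinity give Debye's formulas with uniform remainders: for small $\eta$,
\[
\theta_\nu(x)=x(\sin\alpha_x-\alpha_x\cos\alpha_x)-\frac\pi4+O(\eta),\qquad
\theta'_\nu(x)=\sin\alpha_x\,(1+O(\eta)).
\]
In particular, $\theta_\nu(k)=\pi(j-1/2)+O(j^{-1})$. On the interval $|x-k|\le C_1/(j\sin\alpha)$ we have $\sin^2\alpha_x=\sin^2\alpha\,(1+O(C_1j^{-2}))$, by \eqref{dk}. Hence $\theta_\nu'=\sin\alpha\,(1+O(j^{-1}))$ there when $j$ is large. If $C_1$ is large enough, this interval contains $\mu_{\nu j}$.
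\end{proof}

Only the indices $\nu,j\le2K$ contribute to the sums below. For them
\begin{equation}\label{weight}
\frac1{\sin\alpha}\le C\Big(\frac Kj\Big)^{1/3},\qquad
\sum_{j\le2K}\frac1{\sin^2\alpha}\le CK .
\end{equation}
Applying \eqref{norm} to the zero with index $\lceil3K\rceil$, we find that $\int_0^{3K}xJ_\nu(x)^2\di x\le CK$ for $\nu\le2K+1$. Together with $xJ_\nu'=\nu J_\nu-xJ_{\nu+1}$ and the Cauchy--Schwarz inequality, this shows that $|Q_\nu|+|Q_\nu'|\le C$ on $[K/2,3K]$ for $\nu\le2K$.

The terms of \eqref{T1} with $j<K^{2/5}$ contribute $O(K^{n-3/5})$. In each remaining term we replace $\mu_{\nu j}$ by $k$ and $\theta'_\nu(\mu_{\nu j})$ by $\sin\alpha$. By Lemma~\ref{lmzero} the error is at most
\[
\frac{Cd_\nu}{j\sin^2\alpha}\le Cd_\nu K^{2/3}j^{-5/3},
\]
and these errors also add up to $O(K^{n-3/5})$. Thus
\begin{equation}\label{T2}
T_K(q)=\sum_\nu\sum_{j\ge K^{2/5}}d_\nu\frac{G(k)\,Q_\nu(k)}{\sin\alpha}+O(K^{n-3/5}).
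\end{equation}

We next represent $Q_\nu$ as a Fourier coefficient. Since $2\nu$ is an integer, Neumann's formula and Bessel's integral \cite[\S\S5.43, 2.2]{Wa} give
\[
J_\nu(x)^2=\frac2\pi\int_0^{\pi/2}J_{2\nu}(2x\cos s)\di s
=\frac1{2\pi}\int_{-\pi}^{\pi}E(2x\sin\phi)\,\E^{-2\iu\nu\phi}\di\phi,
\]
where $E(x)=\frac2\pi\int_0^{\pi/2}\E^{\iu x\cos s}\di s$. Therefore
\begin{equation}\label{Qh}
Q_\nu(k)=\frac k2\int_{-\pi}^{\pi}h(2k\sin\phi)\,\E^{-2\iu\nu\phi}\di\phi,
\end{equation}
where
\begin{equation}\label{h}
h(\rho):=\int_0^1q(r)\,rE(\rho r)\di r=\frac2\pi\int_0^1\mathcal R_q(p)\,\E^{\iu\rho p}\di p.
\end{equation}

The endpoint asymptotics of the integral defining $E$ are
\begin{align*}
E(x)&=c_0x^{-1/2}\E^{\iu x}+\frac{2\iu}{\pi x}+O(x^{-3/2}),\\
E'(x)&=\iu c_0x^{-1/2}\E^{\iu x}+O(x^{-3/2}),
\end{align*}
with a constant $c_0$. These estimates hold for all $x>0$, being trivial for $x\le1$, and $E(-x)=\overline{E(x)}$. Inserting them in \eqref{h} and using Plancherel's theorem for the leading terms, we obtain
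\begin{equation}\label{h1}
h(\rho)=\frac\beta\rho+h_1(\rho),\qquad
\int_{|\rho|\ge1}|\rho|\big(|h_1|^2+|h_1'|^2\big)\di\rho<\infty,
\end{equation}
where $\beta=\frac{2\iu}\pi\int_0^1q(r)\di r$. In particular,
\begin{equation}\label{hL1}
\int_{|\rho|\le K}|h|\di\rho\le C\ln K.
\end{equation}

Fix $\varepsilon\in(0,1)$ and an even function $\zeta\in C_0^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. Put $\zeta_K(\rho)=\zeta(\rho/(\varepsilon K))$ and decompose
\[
h=\zeta_Kh+(1-\zeta_K)\frac\beta\rho+h_2,\qquad h_2:=(1-\zeta_K)h_1.
\]
By \eqref{Qh} this gives a decomposition $Q_\nu=Q_\nu^{(0)}+Q_\nu^{(1)}+Q_\nu^{(2)}$. We show that the last two terms are negligible in \eqref{T2}. In what follows $K\le k\le2K+1$.

The function $Q_\nu^{(1)}(k)$ is a Fourier coefficient of a constant multiple of $(1-\zeta_K(2k\sin\phi))/\sin\phi$. The $\phi$-derivatives of this function are bounded uniformly in $K$. Hence $Q^{(1)}_\nu=O((1+\nu)^{-2})$, and by \eqref{weight} its contribution to \eqref{T2} is $O(K^{n-1})$.

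By \eqref{h1}, $\int(|h_2|^2+|h_2'|^2)\di\rho=o(K^{-1})$. Moreover, $h_2(2k\sin\phi)=0$ unless $|\sin\phi|\ge c\varepsilon$. Bessel's inequality therefore gives
\begin{multline*}
\sum_\nu\int_K^{2K+1}\big(|Q_\nu^{(2)}|^2+|\partial_kQ_\nu^{(2)}|^2\big)\di k\\
\le CK^2\int_{|\sin\phi|\ge c\varepsilon}\int_K^{2K+1}\big(|h_2|^2+|h_2'|^2\big)(2k\sin\phi)\di k\di\phi=o(K).
\end{multline*}
For fixed $\nu$, the points $k(\nu,j-1/4)$ are at least $\pi$ apart, by \eqref{dk}. Since $|F(k)|^2\le2\int_k^{k+1}(|F|^2+|F'|^2)$ for any smooth $F$, the sum of $|Q_\nu^{(2)}(k)|^2$ over the indices occurring in \eqref{T2} is $o(K)$. By \eqref{weight} and the Cauchy--Schwarz inequality, $Q_\nu^{(2)}$ contributes at most
\[
CK^{n-2}\cdot o(K^{1/2})\cdot K=o(K^{n-1/2}).
\]

In $Q^{(0)}_\nu$ only neighbourhoods of $\phi=0$ and $\phi=\pm\pi$ occur. We shift the second to the first, using $\E^{-2\pi\iu\nu}=(-1)^n$, and take $\rho=2k\sin\phi$ as the variable of integration. We have then proved the following.

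\begin{lemma}\label{lmred}
Let $\widetilde h(\rho)=h(\rho)+(-1)^nh(-\rho)$. For each fixed $\varepsilon\in(0,1)$,
\[
T_K(q)=\frac14\int\zeta_K(\rho)\,\widetilde h(\rho)\,S_K(\rho)\di\rho+o(K^{n-1/2}),
\]
where
\begin{equation}\label{S}
S_K(\rho)=\sum_\nu\sum_{j\ge K^{2/5}}\frac{d_\nu\,\psi(k/K)}{\sin\alpha\,\cos\phi}\,\E^{\iu(Lk-2\nu\phi)},
\qquad \phi=\arcsin\frac{\rho}{2k}.
\end{equation}
\end{lemma}

\section{Asymptotics of the eigenvalues}\label{sec4}

The sum $S_K$ does not involve the potential. To evaluate it we need to know that no other billiard polygon has length $L$.

\begin{lemma}\label{lmlen}
The number $L$ is algebraic and irrational. If $L=2N'\sin(\pi w'/N')$ with integers $0<w'<N'/2$, then $(w',N')=(w,N)$.
\end{lemma}

\begin{proof}
For a prime $P$ let $v_P$ be an extension of the $P$-adic valuation to the algebraic numbers, with $v_P(P)=1$. Let $\omega$ be a primitive $M$th root of unity, $M\ge2$. Then $v_P(1-\omega)=1/(P^{r-1}(P-1))$ if $M=P^r$, and $v_P(1-\omega)=0$ otherwise \cite[Chs.~1, 2]{Ws}.

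The number $2\sin(\pi w'/N')$ equals $1-\omega'$ times a root of unity, where $\omega'=\E^{2\pi\iu w'/N'}$. In particular $v_N(L)=1+1/(N-1)$. This is not an integer, so $L$ is irrational. If $L=2N'\sin(\pi w'/N')$, then $v_N(1-\omega')$ is congruent to $1/(N-1)$ modulo $1$, which forces $\omega'$ to have order $N$. It follows that $v_P(N')=v_P(N)$ for every prime $P$. Hence $N'=N$ and $w'=w$.
\end{proof}

\begin{lemma}\label{lmsum}
There are $\varepsilon\in(0,1)$ and a Schwartz function $\Psi$ on $\R$ with $\Psi(0)\ne0$ such that
\[
S_K(\rho)=K^{n-1/2}\,\E^{-\iu\rho p_0}\,\Psi(\rho^2/K)+O(K^{n-1})
\]
uniformly in $|\rho|\le\varepsilon K$.
\end{lemma}

\begin{proof}
By \eqref{mult} and \eqref{weight} we may replace $d_\nu$ by $c_n\nu^{n-2}$. Put $\kappa=k/K\in(1,2)$ and $\sigma=\rho/K$, and note that $|\phi|\le\varepsilon$. By \eqref{dk}, the phase $\Phi(\nu,y)=Lk-2\nu\phi$ satisfies
\begin{equation}\label{grad}
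\begin{aligned}
\partial_\nu\Phi&=(L+2\cos\alpha\tan\phi)\frac\alpha{\sin\alpha}-2\phi,\\
\partial_y\Phi&=(L+2\cos\alpha\tan\phi)\frac\pi{\sin\alpha}.
\end{aligned}
\end{equation}

The values of $L\alpha/\sin\alpha$ at $\alpha=0$ and $\alpha=\pi/2$ are $L$ and $\pi L/2$. By Lemma~\ref{lmlen} and the transcendence of $\pi$, neither belongs to $2\pi\Z$. Choose $\delta>0$ so that $L\alpha/\sin\alpha\notin2\pi\Z$ on $[0,\delta]\cup[\pi/2-\delta,\pi/2]$. These two intervals do not contain $\alpha_0$, where the value is $2\pi w$. Let $\chi\in C_0^\infty(0,\pi/2)$ equal $1$ on $[\delta,\pi/2-\delta]$, and insert $1=(1-\chi(\alpha))+\chi(\alpha)$ in \eqref{S}.

\emph{The part with $1-\chi$.} Fix $j$. We have to sum over two intervals of $\nu$, on which $\kappa$ and $\alpha$ are monotone. If $\varepsilon$ is small, $\partial_\nu\Phi$ stays at a fixed distance from $2\pi\Z$ on each of them. It has uniformly bounded variation, being a smooth function of $(\kappa,\alpha,\sigma)$ up to $\alpha=0$. The amplitude is $K^{n-2}/\sin\alpha$ times another such function, so its supremum and variation are at most $CK^{n-2}(K/j)^{1/3}$. We sum by parts, using
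\[
\E^{\iu\Phi(\nu)}=\frac{\E^{\iu\Phi(\nu+1)}-\E^{\iu\Phi(\nu)}}{\E^{\iu(\Phi(\nu+1)-\Phi(\nu))}-1}.
\]
This bounds the sum over $\nu$ by $CK^{n-2}(K/j)^{1/3}$. Summation over $j\le2K$ gives $O(K^{n-1})$.

\emph{The part with $\chi$.} Here $\nu\asymp y\asymp K$, so for large $K$ the sum extends over a full translate of $\Z^2$. The amplitude is $K^{n-2}$ times a smooth compactly supported function of $(\nu,y)/K$, and $\Phi$ is $K$ times a smooth function of $(\nu,y)/K$. Both depend smoothly on $\sigma$. Poisson's formula turns the sum into a sum over $(w',N')\in\Z^2$ of integrals with phases $\Phi-2\pi w'\nu-2\pi N'y$, multiplied by constants of modulus one. By \eqref{grad}, the gradient of such a phase is
\[
\Big(\frac{L\alpha}{\sin\alpha}-2\pi w',\ \frac{L\pi}{\sin\alpha}-2\pi N'\Big)+O(\varepsilon).
\]
The displayed vector vanishes only when $\alpha=\pi w'/N'$ and $L=2N'\sin\alpha$. By Lemma~\ref{lmlen}, this requires $(w',N')=(w,N)$. For all other pairs and small $\varepsilon$, the gradient is at least $c(1+|w'|+|N'|)$ on the support of the amplitude. Integration by parts shows that these pairs together contribute $O(K^{-\infty})$.

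In the remaining integral we use the variables $\kappa$ and $p=\cos\alpha$, for which $\di\nu\di y=\pi^{-1}K^2\kappa\sin\alpha\di\kappa\di p$. Up to a non-zero constant factor, the integral is
\[
K^n\iint\frac{\psi(\kappa)\kappa^{n-1}p^{n-2}\chi(\alpha)}{\cos\phi}\,\E^{\iu K\kappa\Theta}\di p\di\kappa,
\]
where $\phi=\arcsin(\sigma/2\kappa)$ and
\[
\Theta=L-2N\sin\alpha+2p(N\alpha-\pi w-\phi).
\]
We have $\partial_p\Theta=2(N\alpha-\pi w-\phi)$ and $\partial_p^2\Theta=-2N/\sin\alpha$. So there is exactly one critical point in $p$, at $\alpha=\alpha_0+\phi/N$, and it is non-degenerate. The critical value of $\kappa\Theta$ is
\[
\kappa\big(L-2N\sin(\alpha_0+\phi/N)\big)=-\sigma p_0+\sigma^2\Lambda(\kappa,\sigma),
\]
where $\Lambda$ is smooth and $\Lambda(\kappa,0)=\sin\alpha_0/(4N\kappa)$. For small $\varepsilon$ we thus have $|\partial_\kappa\Lambda|\ge c$.

The method of stationary phase in $p$, with parameters $\kappa$ and $\sigma$, now gives
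\begin{gather*}
S_K(\rho)=K^{n-1/2}\,\E^{-\iu\rho p_0}\,\Psi(\rho^2/K,\sigma)+O(K^{n-1}),\\
\Psi(s,\sigma):=\int A(\kappa,\sigma)\,\E^{\iu s\Lambda(\kappa,\sigma)}\di\kappa .
\end{gather*}
Here $A$ is smooth and compactly supported in $\kappa$, and $A(\kappa,0)$ is a non-zero constant times $\psi(\kappa)\kappa^{n-3/2}$. Integration by parts in $\kappa$ shows that $\Psi(s):=\Psi(s,0)$ is a Schwartz function and that $|\partial_\sigma\Psi(s,\sigma)|\le C(1+|s|)^{-1}$. Hence
\[
|\Psi(\rho^2/K,\sigma)-\Psi(\rho^2/K)|\le\frac{C|\sigma|}{1+K\sigma^2}\le CK^{-1/2}.
\]
Finally, $\Psi(0)\ne0$ because $\psi\ge0$ and $\psi\not\equiv0$.
\end{proof}

It remains to pass from $T_K$ to the eigenvalues of $H_V$.

\begin{lemma}\label{lmpert}
For $V\in L^\infty(B)$,
\[
\sum_m\big(\lambda_m(V)-\lambda_m(0)\big)\,g_K(\lambda_m(0))=T_K(\overline V)+O(K^{n-1}).
\]
\end{lemma}

\begin{proof}
Let $f(\lambda)=-\int_\lambda^\infty g_K$. This function vanishes for $\lambda\ge4K^2$, and $|f''|=|g_K'|\le C/K$. For $0\le s\le1$ we have $|\lambda_m(sV)-\lambda_m(0)|\le\|V\|_\infty$, so $H_{sV}$ has at most $CK^n$ eigenvalues below $4K^2$. By Taylor's formula, the sum in the lemma differs by $O(K^{n-1})$ from
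\[
\tr f(H_V)-\tr f(H_0)=\int_0^1\tr\big(Vg_K(H_{sV})\big)\di s .
\]
This identity follows from the formula for the derivatives of the analytic eigenvalue branches of $H_{sV}$, only finitely many of which contribute.

Put $D=g_K(H_{sV})-g_K(H_0)$. Let $e$ and $e'$ be eigenfunctions of $H_0$ and $H_{sV}$, with eigenvalues $\lambda$ and $\lambda'$. Since $(\lambda'-\lambda)(e,e')=s(Ve,e')$,
\[
|(De,e')|=|g_K(\lambda')-g_K(\lambda)|\,|(e,e')|\le CK^{-1}|(Ve,e')|.
\]
The left side vanishes unless $\min(\lambda,\lambda')<4K^2$. Summing over orthonormal eigenbases, we see that the Hilbert--Schmidt norm of $D$ is at most $CK^{n/2-1}$. Its rank is at most $CK^n$, so its trace norm is at most $CK^{n-1}$. Thus
\[
\tr\big(Vg_K(H_{sV})\big)=\tr\big(Vg_K(H_0)\big)+O(K^{n-1})
\]
uniformly in $s$. The kernel of $g_K(H_0)$ is radial on the diagonal, so the last trace equals $T_K(\overline V)$.
\end{proof}

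\begin{proof}[Proof of Theorem~\ref{thas}]
Take $q=\overline V$. Lemmas~\ref{lmred} and~\ref{lmsum}, together with \eqref{hL1}, give
\begin{equation}\label{last}
K^{1/2-n}\,T_K(q)=\frac14\int_\R\widetilde h(\rho)\,\E^{-\iu\rho p_0}\,\Psi(\rho^2/K)\di\rho+o(1).
\end{equation}
We have dropped $\zeta_K$ here, which is allowed because $\widetilde h$ is bounded and $\Psi$ decays rapidly.

By \eqref{h}, $\widetilde h$ is the Fourier transform of the even or odd extension of $\frac2\pi\mathcal R_V$ to $(-1,1)$. The formula
\begin{equation}\label{abel}
\mathcal R_V(\sqrt t\,)=\frac12\int_t^1\frac{\overline V(\sqrt s\,)}{\sqrt{s-t}}\di s
\end{equation}
shows that $\mathcal R_V$ is bounded and continuous on $(0,1)$. The function $\rho\mapsto\Psi(\rho^2)$ is Schwartz. Up to a constant factor, the integral in \eqref{last} is therefore the value at $p_0$ of the convolution of this extension with an approximate identity. The right side of \eqref{last} tends to $\Psi(0)\mathcal R_V(p_0)$. Lemma~\ref{lmpert} completes the proof, with $c_*=\Psi(0)$.
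\end{proof}

\begin{proof}[Proof of Corollary~\ref{cormean}]
By Weyl's law, $g_K(\lambda_m(0))\ne0$ only for $m\asymp K^n$. The sums in Theorem~\ref{thas} for $V_1$ and $V_2$ thus differ by $o(K^{n-1/2})$. Hence $\mathcal R_{V_1-V_2}$ vanishes at all the points $\cos(\pi w/N)$, and by continuity on all of $(0,1)$. Multiplying \eqref{abel} by $(t-\tau)^{-1/2}$ and integrating over $t\in(\tau,1)$, we obtain
\[
\int_\tau^1(\overline{V_1}-\overline{V_2})(\sqrt s\,)\di s=0
\]
for every $\tau\in(0,1)$. So $\overline{V_1}=\overline{V_2}$ almost everywhere.
\end{proof}

\section{The trace formula and uniqueness}\label{sec5}

Put $Z_V(t)=\tr\E^{-tH_V}$. We expand this trace to second order in $V$, as Smith and Zworski \cite{SZ} do for bounded potentials in $\R^n$. The boundary enters through the linear term, and that term depends only on $\overline V$.

\begin{proof}[Proof of Theorem~\ref{thtr}]
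By H\"older's inequality for Schatten norms, the trace of the term of order $r$ in Duhamel's series is at most $t^r\|V\|_\infty^rZ_0(t)/r!$ in modulus. Hence
\begin{equation}\label{duh}
Z_V(t)=Z_0(t)-t\tr\big(V\E^{-tH_0}\big)+\int_0^t(t-s)F(s,t)\di s+O(t^{3-n/2}),
\end{equation}
where
\[
F(s,t)=\iint_{B\times B}V(x)V(x')\,P_s(x,x')P_{t-s}(x,x')\di x\di x'
\]
and $P_s$ is the Dirichlet heat kernel of $B$.

Let $\Gamma_s(x-x')$ be the heat kernel of $\R^n$. Then $0\le P_s\le\Gamma_s$ and
\[
\Gamma_s\Gamma_{t-s}=(4\pi t)^{-n/2}\,\Gamma_{s(t-s)/t}.
\]
The integral of $\Gamma_s\Gamma_{t-s}$ over $B\times B$ is therefore at most $(4\pi t)^{-n/2}|B|$. The integral of $P_sP_{t-s}$ is $Z_0(t)=(4\pi t)^{-n/2}(|B|+o(1))$. So the non-negative difference of these two kernels has integral $o(t^{-n/2})$, uniformly in $s$. Extending $V$ by zero, and noting that $s(t-s)/t\le t$, we get
\[
(4\pi t)^{n/2}F(s,t)=\big(V,\Gamma_{s(t-s)/t}*V\big)+o(1)=\int_BV^2\di x+o(1)
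\]
uniformly in $s\in(0,t)$.

Now subtract \eqref{duh} for $\overline V$ from \eqref{duh} for $V$. The linear terms cancel exactly, because $P_t(x,x)$ is radial. What remains is
\[
Z_V(t)-Z_{\overline V}(t)=\frac{t^2}{2(4\pi t)^{n/2}}\Big(\int_B\big(V^2-\overline V^{\,2}\big)\di x+o(1)\Big).
\]
Since $\overline V$ is the orthogonal projection of $V$ onto the radial functions, the last integral equals $\int_B(V-\overline V)^2\di x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Under either hypothesis, the eigenvalues of the Dirichlet Laplacians on $\Omega$ and on $B$ differ by a bounded sequence. Their heat traces therefore agree up to a factor $1+O(t)$. By Brown's theorem \cite{Br}, the Dirichlet heat trace of a bounded Lipschitz domain equals
\[
(4\pi t)^{-n/2}\Big(|\Omega|-\frac{\sqrt{\pi t}}2|\partial\Omega|+o(\sqrt t\,)\Big),\qquad t\to0+.
\]
So $\Omega$ and $B$ have the same volume and the same surface area. By the equality case of the isoperimetric inequality, $\Omega$ is a translate of $B$, and we may assume $\Omega=B$.

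Corollary~\ref{cormean} now gives $\overline V=V_0$. If the two spectra coincide, the sum in Theorem~\ref{thtr} vanishes identically, and so $V=\overline V=V_0$. If $n\ge3$ and $\lambda_m(V)-\lambda_m(V_0)=o(m^{-2/n})$, the modulus of that sum is at most
\[
Ct\sum_m|\lambda_m(V)-\lambda_m(V_0)|\,\E^{-ctm^{2/n}}=o(t^{2-n/2}),
\]
and the conclusion is the same.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corsize}]
Corollary~\ref{cormean} gives $\overline{V_1}=\overline{V_2}$. Theorem~\ref{thtr} then gives $\|V_1-\overline{V_1}\|_{L^2}=\|V_2-\overline{V_2}\|_{L^2}$. The assertions follow from orthogonality and the triangle inequality.
\end{proof}

\end{document}
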